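\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\G}{\mathrm{G}_2}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Vol}{Vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title{Killing spinors and convex hypersurfaces}
\author{Claude}
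\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study compact seven-manifolds with a real Killing spinor preserved by a four-dimensional torus, the largest possible. The action has finitely many singular orbits, each labelled by a primitive vector in $\Z^4$. We prove that a finite family of primitive vectors occurs if and only if the vectors are distinct, span $\R^4$ and add up to zero. The cones over these manifolds have holonomy $\Spin(7)$.

The proof reduces the Killing equation to a Minkowski problem of order six for a convex hypersurface in $\R^4$. We solve this problem for every measure satisfying the hypotheses of the classical Minkowski theorem.
\end{abstract}

\renewcommand{\thefootnote}{\fnsymbol{footnote}}
\footnotetext{\emph{MSC class 2020}: \emph{Primary} 53C25; \emph{Secondary} 53A15, 53C27, 53C29, 35J96}
\renewcommand{\thefootnote}{\arabic{footnote}}

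\section{Introduction}
A real Killing spinor on a Riemannian spin manifold is a nonzero solution of
\begin{equation}\label{eqn:killing}
\nabla_X\Psi=\lambda X\cdot\Psi,\qquad \lambda\in\R\setminus\{0\}.
\end{equation}
A complete manifold carrying one is compact and Einstein. By \cite{Bar}, its universal cover is a round sphere, a Sasaki-Einstein or $3$-Sasakian manifold, a nearly K\"ahler six-manifold, or a nearly parallel $\G$-manifold.

The local existence of such metrics is well understood. A hypersurface inherits spinors satisfying an intrinsic system, and real analytic solutions of that system can be extended. For parallel spinors see \cite{BGM,AMM}; for Killing spinors see \cite{Conti}, and the theorem of Conti and Segnan Dalmasso \cite{CS}, which holds in every signature. These results give a germ of a metric along the hypersurface, and do not say when it closes up to a compact manifold. For nearly K\"ahler metrics of cohomogeneity one, this last step was carried out by Foscolo and Haskins \cite{FH}.

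\smallskip
In dimension seven, a solution of \eqref{eqn:killing} amounts, after rescaling, to a $\G$-structure $\varphi$ with $d\varphi=4{*\varphi}$ (see \cite{FKMS}). The structure is called \emph{proper} if the cone has holonomy $\Spin(7)$. The classical proper examples are homogeneous, or obtained by squashing a $3$-Sasakian metric \cite{FKMS,GS}; the latter can have any second Betti number \cite{BGMR}. An inhomogeneous example on the Berger space appears in \cite{SS}. For Sasaki-Einstein metrics there is a general existence theorem in the toric case \cite{FOW}, and it is natural to ask for a counterpart in the proper case.

A torus preserving $\varphi$ has dimension at most four. Madsen and Swann \cite{MS7} described $\Spin(7)$-metrics with $T^4$-symmetry locally, by an ansatz of Gibbons-Hawking type; see also \cite{MS}. Russo and Swann \cite{RS} studied nearly parallel structures with $T^3$-symmetry, and remarked that no complete example with $T^4$-symmetry was known. Toric Sasaki-Einstein metrics are not examples, because their four-torus rotates the Killing spinors. The analogous problem in dimension six was reduced to a scalar equation by Moroianu and Nagy \cite{MN}, and its orbit space was described by Dixon \cite{Dixon}.

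\smallskip
In this paper we solve the existence problem for nearly parallel $\G$-structures with $T^4$-symmetry. On a compact manifold, such an action is free outside finitely many orbits. Each of these is fixed by a circle with a preferred primitive generator $u_\alpha\in\Z^4$, which we call its \emph{weight}. Our main result (Theorem~\ref{thm:main}) is that
\begin{quote}
\emph{primitive vectors $u_1,\dots,u_N\in\Z^4$ are the weights of a compact nearly parallel $\G$-manifold with $T^4$-symmetry if and only if they are distinct, span $\R^4$, and satisfy $u_1+\dots+u_N=0$.}
\end{quote}
No smallness, genericity or further symmetry is assumed. The structures are all proper, with $b_2=N-5$ and $b_3=3N-10$ (Corollary~\ref{cor:topology}). The simplest one lives on a $2$-connected manifold which has no Sasakian structure.

We realize the orbit space as the boundary of a convex body in $\R^4$, with its equiaffine geometry. The Killing equation becomes one scalar equation for the support function (Proposition~\ref{prop:ansatz}), and the weights appear as point masses on its right-hand side. The conditions on the weights are then those of the Minkowski problem. We solve the equation by a degree argument (Theorem~\ref{thm:minkowski}). The essential step is an a priori estimate which uses only the sign of the right-hand side (Proposition~\ref{prop:estimate}). We do not prove that the solution is unique.

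\section{Convex hypersurfaces in affine space}
In this section we express the equiaffine geometry of a convex hypersurface through its support function, and introduce the operator to be studied. The background material is classical; see \cite{LSZ}.

Let $\xi$ be the position vector of $S^3\subset\R^4$, $D$ the round connection and $d\xi$ the round volume form. For a function $f$ on $S^3$, set $r_f=D^2f+f\id$. Let $h$ be a smooth function such that $r=r_h$ is positive definite. Then $h$ is the support function of a convex body $K$, whose boundary is parametrized by $y=Dh+h\xi$, with $dy=r$. The tensor $U=\cof r=(\det r)r^{-1}$ is divergence-free. Define
\[
p=(\det r)^{-1/5},\quad x=\frac{\xi}{p},\quad n=Dp+p\xi,\quad g=\frac rp,\quad S=r^{-1}r_p,\quad \tau=\tr S .
\]
Here $x$ is the affine conormal, $n$ the affine normal, $g$ the Blaschke metric and $S$ the affine shape operator. We write $S^\circ$ for the trace-free part of $S$. The volume form of $g$ is $dv=p^{-4}d\xi$. In this section and in Sections~\ref{sec:torus} and~\ref{sec:estimates}, the symbols $\nabla$, $\Delta=\tr\nabla^2$, $*$ and norms of tensors on $S^3$ refer to $g$. Subscripts $i,j,k,l$ refer to an oriented $g$-orthonormal frame with dual coframe $\omega^i$; on functions they denote covariant derivatives. Repeated indices are summed.

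It follows from the definitions that $(x,x_1,x_2,x_3)$ and $(n,y_1,y_2,y_3)$ are dual bases of $\R^4$, and that $\det(x,x_1,x_2,x_3)=1$ for the standard orientation. Differentiating these relations gives
\begin{equation}\label{eqn:structure}
y_{ij}=C_{ijk}y_k-\delta_{ij}n,\qquad x_{ij}=-C_{ijk}x_k-S_{ij}x,\qquad n_i=S_{ij}y_j,
\end{equation}
with $C$ totally symmetric and trace-free. In particular, $\Delta y=-3n$ and $\Delta x=-\tau x$.

\begin{lemma}\label{lemma:affine}
The following identities hold, $f$ being any function:
\begin{gather}
\Ric_{ij}=C_{ikl}C_{jkl}+\tfrac12(S_{ij}+\tau\delta_{ij}),\qquad (\Div S)_j=\tau_j+C_{jkl}S_{kl},\label{eqn:gauss}\\
\tr(Ur_{pf})=p^{-5}(\Delta f+\tau f).\label{eqn:laplace}
\end{gather}
\end{lemma}
\begin{proof}
Apply the identity $f_{jii}-f_{iij}=\Ric_{jk}f_k$ to $y$ and to $x$, using \eqref{eqn:structure}. Writing $(C^2)_{ij}=C_{ikl}C_{jkl}$, the tangential components give
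\[\Ric=\Div C+C^2+2S,\qquad \Ric=-\Div C+C^2-S+\tau g,\]
and the component along $x$ gives the formula for $\Div S$. For \eqref{eqn:laplace}, note that $\Delta f=p^4\Div_D(p^2U\,Df)$ and expand.
\end{proof}

We now set
\begin{equation}\label{eqn:E}
E=-\Delta\tau+\tfrac32\tau^2-\tfrac52\abs{S}^2=-\Delta\tau+\tfrac23\tau^2-\tfrac52\abs{S^\circ}^2,\qquad \cM(h)=E\det r .
\end{equation}
The operator $\cM$ has order six. It is invariant under translations of $K$, and homogeneous of degree $-1/5$. By \eqref{eqn:laplace}, if $q=p\tau$, the equation $\cM(h)=m$ is equivalent to the system
\begin{equation}\label{eqn:system}
\begin{cases}
\det r=p^{-5},\\
\Div_D(U\,Dp)+p\tr U=qp^{-6},\\
\Div_D(U\,Dq)+q\tr U=5\tr(r\cof r_p)-m .
\end{cases}
\end{equation}
A similar splitting is used for the affine maximal surface equation in \cite{TW}. We will also need the quantity $\cH=\int\tau\,dv$, which is homogeneous of degree $4/5$, and the $\R^4$-valued two-form
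\begin{equation}\label{eqn:F}
F=*\beta,\qquad \beta_i=\tfrac1{10}\tau_ix+\tfrac3{20}\tau x_i-\tfrac14S_{ij}x_j .
\end{equation}

\begin{lemma}\label{lemma:F}
We have $dF=-\frac1{10}\xi\,\cM(h)\,d\xi$. Moreover,
\begin{equation}\label{eqn:moments}
\int \xi\,\cM(h)\,d\xi=0,\qquad \int y\otimes\xi\,\cM(h)\,d\xi=\tfrac12\cH\id .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eqn:structure} and \eqref{eqn:gauss}, $\Div(S\nabla x)=\tau_ix_i-\abs S^2x$. Hence
\[\Div\beta=\bigl(\tfrac1{10}+\tfrac3{20}-\tfrac14\bigr)\tau_ix_i+\bigl(\tfrac1{10}\Delta\tau-\tfrac3{20}\tau^2+\tfrac14\abs S^2\bigr)x=-\tfrac1{10}Ex .\]
Since $x\,dv=\xi\det r\,d\xi$, this gives the formula for $dF$ and the first integral. The second integral equals $10\int y_i\otimes\beta_i\,dv$. Integration by parts gives
\[\int\tau_i\,y_i\otimes x\,dv=\int\tau(3n\otimes x-y_i\otimes x_i)\,dv,\qquad \int n_j\otimes x_j\,dv=\int\tau\,n\otimes x\,dv.\]
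So the second integral is $\frac12\int\tau(n\otimes x+y_i\otimes x_i)\,dv=\frac12\cH\id$.
\end{proof}

\section{Killing spinors and torus actions}\label{sec:torus}
In this section we find the conditions that the weights must satisfy. We then show how a solution of $\cM(h)=0$ produces a Killing spinor.

A $\G$-structure is a three-form which in some orthonormal coframe $f^0,\dots,f^3$, $e^1,e^2,e^3$ satisfies
\begin{equation}\label{eqn:G2}
\begin{split}
\varphi&=f^{123}-\sum f^i\wedge(f^0\wedge e^i+e^{jk}),\\
*\varphi&=f^0\wedge e^{123}-\sum f^{jk}\wedge(f^0\wedge e^i+e^{jk}),
\end{split}
\end{equation}
the sums being cyclic. It is \emph{nearly parallel} if $d\varphi=4{*\varphi}$; the Einstein constant is then $6$. If a torus preserves $\varphi$, then $d\varphi$, and hence $*\varphi$, vanishes on its orbits. Every $5$-plane contains a coassociative $4$-plane, so a torus acting effectively has dimension at most four.

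Let $T=\R^4/2\pi\Z^4$ act effectively on a compact connected nearly parallel $\G$-manifold $(M,\varphi)$, and let $X_a$ be the vector field generated by $a\in\R^4$. Define the multi-moment map $x\colon M\to\R^4$ by
\[\varphi(X_a,X_b,X_c)=\det(x,a,b,c).\]
It will coincide with the affine conormal in our construction. The local part of the next result is a version for the link of results in \cite{MS7}.

\begin{proposition}\label{prop:necessary}
The action is free outside finitely many orbits. The stabilizer of each of these is a circle, generated by a primitive vector $u_\alpha\in\Z^4$ which is a positive multiple of $x$. These weights are distinct, span $\R^4$ and add up to zero. Moreover, $\pi_1(M)=\Z^4/\langle u_\alpha\rangle$.
\end{proposition}
\begin{proof}
The stabilizer $H$ of a point embeds in $\G$ and fixes the tangent space $W$ of the orbit pointwise. The fixed space of a nontrivial element of $\G$ is closed under the cross product, so it has dimension at most three. The fixed space of a maximal torus is a line. Therefore either $H$ is trivial, or $\dim H=1$ and $W$ is associative. In the second case $H$ is an abelian subgroup of $\SU(2)$, hence a circle, and it acts on $W^\perp=\R^4$ as the Hopf circle. So the singular orbits are isolated and $M/T$ is a closed $3$-manifold.

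We have $\det(dx,a,b,c)=-4{*\varphi}(X_a,X_b,X_c,\cdot)$. At a free point, $\varphi$ vanishes on $W^\perp$. The group $\G$ acts transitively on such $3$-planes (see \cite[\S2]{MS}), so we may assume that $W$ is spanned by $f_0,\dots,f_3$. Identifying $W$ with $\R^4$, \eqref{eqn:G2} shows that $x$ is a nonzero multiple of $f_0$, and $dx(e_i)$ a nonzero multiple of $f_i$. Thus $\pi=x/\abs x\colon M/T\to S^3$ is a local diffeomorphism there.

At a singular point, $x$ is a nonzero element of the Lie algebra of $H$, which defines $u_\alpha$. The components of $x$ transverse to $u_\alpha$ are the functions $\varphi(X_{u_\alpha},X_a,X_b)$. By the formula for $dx$, their leading term on $W^\perp$ is a nonzero multiple of the hyperk\"ahler moment map of the Hopf action. So the orbit is isolated in its fibre, and all fibres of $\pi$ are finite.

Remove the images of the singular orbits from $S^3$. Over what is left, $\pi$ is a connected covering of a simply connected space, hence a diffeomorphism. Counting ends shows that $\pi$ is bijective. In particular the weights are distinct.

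At a singular point, choose $b_1,b_2,b_3\in\R^4$ whose vector fields are an orthonormal basis of $W$ on which $\varphi=1$. Then $\det(u_\alpha,b_1,b_2,b_3)>0$. The group $\G$ is transitive on such frames, and their stabilizer $\SU(2)$ is transitive on the generators of its circles. So the leading term of $\pi$ has the same oriented model at every singular orbit. Hence the Chern class of the principal $T$-bundle on a small sphere around the $\alpha$-th point is $\pm u_\alpha$, with a sign independent of $\alpha$. These spheres together bound, so $\sum u_\alpha=0$.

The singular orbits have codimension four, so the homotopy sequence of the bundle gives $\pi_1(M)=\Z^4/\langle u_\alpha\rangle$. This group is finite by Myers' theorem, so the weights span.
\end{proof}

The following construction is a conical form of the ansatz of \cite{MS7}, written in terms of one function. We verify it directly.

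\begin{proposition}\label{prop:ansatz}
Assume that $r>0$, $\tau>0$ and $\cM(h)=0$ on an open subset of $S^3$. Let $\theta$ be a connection on a principal $T$-bundle over this set with $d\theta=F$, and write $\theta=\theta^0x+\theta^ix_i$. Then
\begin{equation}\label{eqn:phi}
\varphi=\theta^{123}+\tfrac14\theta^0\wedge\omega^i\wedge\theta^i-\tfrac{\tau}{40}\,\theta^i\wedge*\omega^i
\end{equation}
is a $T$-invariant nearly parallel $\G$-structure, with multi-moment map $x$.
\end{proposition}
\begin{proof}
The form \eqref{eqn:phi} is \eqref{eqn:G2} for the coframe
\[f^i=\theta^i,\qquad f^0=\sqrt{5/(2\tau)}\,\theta^0,\qquad e^i=-\sqrt{\tau/40}\,\omega^i.\]
Write $\hat\theta^1=\theta^{23}$, and so on cyclically. Then
\[4{*\varphi}=\theta^0\wedge\hat\theta^i\wedge\omega^i-\tfrac\tau{10}\,\hat\theta^i\wedge*\omega^i-\tfrac\tau{40}\,\theta^0\wedge dv .\]
The terms of \eqref{eqn:phi} do not depend on the frame, since
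\begin{gather*}
\theta^{123}=\tfrac16\det(x,\theta,\theta,\theta),\qquad \theta^0=\langle n,\theta\rangle,\\
\eta:=\omega^i\wedge\theta^i=\langle dy\wedge\theta\rangle,\qquad \zeta:=\theta^i\wedge*\omega^i=\tfrac12\det(x,\theta,dx,dx).
\end{gather*}
Writing $F=F^0x+F^ix_i$ and differentiating these expressions, we find
\begin{align*}
d\theta^{123}&=\theta^0\wedge\hat\theta^i\wedge\omega^i+F^i\wedge\hat\theta^i,\\
d(\theta^0\wedge\eta)&=(S_{ij}-\tau\delta_{ij}){*\omega^j}\wedge\hat\theta^i+F^0\wedge\eta+\theta^0\wedge\omega^i\wedge F^i,\\
d(\tau\zeta)&=\tau_i\,dv\wedge\theta^i+3\tau\,\theta^0\wedge dv .
\end{align*}
By \eqref{eqn:F}, $F^0=\frac1{10}{*d\tau}$ and $F^i=(\frac3{20}\tau\delta_{ij}-\frac14S_{ij}){*\omega^j}$. In particular $F^0\wedge\eta=\frac1{10}\tau_i\,dv\wedge\theta^i$ and $\omega^i\wedge F^i=\frac\tau5dv$. Substituting, we get $d\varphi=4{*\varphi}$.
\end{proof}

\section{Estimates for the hypersurface}\label{sec:estimates}
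In this section we show that the curvature of $\partial K$ is controlled as soon as $\tau$ and $E$ have the right sign. We call a smooth function $h$ on $S^3$ \emph{admissible} if $r>0$, $\tau>0$ and $E\geq0$.

When $E=0$, the metric $\tau g$ is proportional to the quotient of an Einstein metric. The first lemma shows that a lower Ricci bound survives when $E\geq0$.

\begin{lemma}\label{lemma:heat}
There is a universal constant $c$ such that, for every admissible $h$:
\begin{enumerate}
\item if $f\geq0$ and $\Delta f\geq-2\tau f$, then $\cH\max f\leq c\int\tau f\,dv$;
\item $\int\tau^2\,dv\leq c\,\cH\min\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
Set $\sigma=\frac12\log\tau$ and $\hat g=\tau g$. The operator $L=\tau^{-1}\Delta$ is the weighted Laplacian of $\hat g$ for the measure $\tau\,dv=e^{-\sigma}dv_{\hat g}$. By the formulae for a conformal change, its Bakry-\'Emery tensor of dimension four is
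\[
\Ric(\hat g)+\hat\nabla^2\sigma-d\sigma\otimes d\sigma=\Ric+2\abs{d\sigma}^2g-2\,d\sigma\otimes d\sigma-\frac{\Delta\tau}{2\tau}\,g .
\]
The eigenvalues of $S^\circ$ are at least $-\sqrt{2/3}\,\abs{S^\circ}$. By \eqref{eqn:gauss} and \eqref{eqn:E}, the tensor above is therefore at least
\[\Bigl(\frac\tau3-\frac{\abs{S^\circ}}{\sqrt6}+\frac{5\abs{S^\circ}^2}{4\tau}\Bigr)g\geq\frac3{10}\,\hat g .\]
Under this bound, the diameter of $\hat g$ is bounded by a universal constant \cite{Qian}. Moreover, positive solutions of $\partial_sw=Lw$ satisfy the Li-Yau inequality
\[w(s,P)\leq w(s',P')\,(s'/s)^2\exp\frac{d(P,P')^2}{4(s'-s)},\qquad 0<s<s'\]
(see \cite{BQ}). Let $k_s$ be the heat kernel relative to the probability measure $\tau\,dv/\cH$. Comparing $k_1$ with $k_{1/2}$ and $k_2$ and integrating, we obtain $c^{-1}\leq k_1\leq c$.

In the first statement $Lf\geq-2f$, so $f\leq e^2e^Lf$. For the second, \eqref{eqn:E} gives $L\tau\leq\frac23\tau$, so $e^L\tau\leq e^{2/3}\tau$. Both claims follow from the bounds on $k_1$.
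\end{proof}

The quantity $P$ in the next lemma is the squared length of the Killing field $X_\ell$ in the metric of Proposition~\ref{prop:ansatz}.

\begin{lemma}\label{lemma:killing}
Let $h$ be admissible and $\ell\in\R^4$. Set $f=\langle\ell,y\rangle$, $\nu=\langle\ell,n\rangle$ and
\[P=\abs{\nabla f}^2+\frac{5\nu^2}{2\tau}.\]
Then $\max P\leq c\,(\min\tau)\max f^2$, with $c$ universal.
\end{lemma}
\begin{proof}
Let $C_f=C(\nabla f,\cdot,\cdot)$ and $W=\nabla\nu-\nu\nabla\log\tau$. By \eqref{eqn:structure} and \eqref{eqn:gauss},
\[\nabla^2f=C_f-\nu g,\qquad\nabla\nu=S\nabla f,\qquad \Delta\nu=\langle\nabla\tau,\nabla f\rangle+2\langle C_f,S^\circ\rangle-\tau\nu .\]
The Bochner formula and a direct differentiation give
\begin{align*}
\tfrac12\Delta\abs{\nabla f}^2&=2\abs{C_f}^2+3\nu^2-\tfrac52S(\nabla f,\nabla f)+\tfrac\tau2\abs{\nabla f}^2,\\
\tfrac12\Delta\frac{\nu^2}\tau&=\frac{\abs W^2}\tau+S(\nabla f,\nabla f)-\langle W,\nabla f\rangle+\frac{2\nu}\tau\langle C_f,S^\circ\rangle-\nu^2-\frac{\nu^2\Delta\tau}{2\tau^2}.
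\end{align*}
Eliminating $\Delta\tau$ by \eqref{eqn:E}, we get
\[
\tfrac12\Delta P=2\Bigl\lvert C_f+\frac{5\nu}{4\tau}S^\circ\Bigr\rvert^2+\frac52\Bigl(\frac{\abs W^2}\tau-\langle W,\nabla f\rangle\Bigr)+\frac\tau2\abs{\nabla f}^2-\frac{\nu^2}3+\frac{5\nu^2E}{4\tau^2}.
\]
Since $\frac52\abs W\abs{\nabla f}\leq\frac{3}{2\tau}\abs W^2+\frac{25}{24}\tau\abs{\nabla f}^2$, it follows that
\begin{equation}\label{eqn:P}
\tfrac12\Delta P\geq\abs W^2/\tau-\tau P .
\end{equation}

Write $A=\max P$ and $I=\int\tau\abs{\nabla f}^2$, all integrals being relative to $dv$. Integrating \eqref{eqn:P}, and the inequality $\Delta\tau/\tau\leq\frac23\tau$, gives
\[\int\frac{\abs W^2}\tau\leq A\cH,\qquad\int\abs{\nabla\log\tau}^2\leq\tfrac23\cH .\]
Using $\Delta f=-3\nu$ and $\nu^2\leq A\tau$, we deduce
\[3\int\nu^2=\int\langle W+\nu\nabla\log\tau,\nabla f\rangle\leq 2\sqrt{A\cH I}.\]
By \eqref{eqn:P} and Lemma~\ref{lemma:heat}, $A\cH\leq c\int\tau P\leq cI+c\sqrt{A\cH I}$. Hence $A\cH\leq cI$. On the other hand,
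\begin{align*}
I=-\int f\bigl(\langle\nabla\tau,\nabla f\rangle-3\tau\nu\bigr)&\leq\max\abs f\,\sqrt A\int\bigl(\abs{\nabla\tau}+3\tau^{3/2}\bigr)\\
&\leq c\max\abs f\,\sqrt A\,\Bigl(\cH\int\tau^2\Bigr)^{1/2}.
\end{align*}
By Lemma~\ref{lemma:heat} the last factor is at most $c\,\cH\sqrt{\min\tau}$, and the statement follows.
\end{proof}

\begin{proposition}\label{prop:estimate}
If $h$ is admissible and $1\leq h\leq\Lambda$, there is a constant $c$ depending only on $\Lambda$ such that
\begin{equation}\label{eqn:bounds}
c^{-1}\id\leq r\leq c\id,\qquad\tau\geq c^{-1},\qquad\int\tau^2\,d\xi\leq c .
\end{equation}
In particular, $\cH$ is bounded above and below by positive constants.
\end{proposition}
\begin{proof}
Following Tso \cite{Tso}, consider a maximum point of $w=p/(h-\frac12)$. At that point $r_p=w(r-\frac12\id)+(h-\frac12)D^2w$, so
\[0<\tau\leq w\bigl(3-\tfrac12\tr r^{-1}\bigr).\]
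Hence $\det r>\frac18$ and $w<4$ there. We conclude that $p\leq4\Lambda$ everywhere, and that $\min\tau\leq12$.

If $\ell$ is tangent to $S^3$ at a point, then $\abs{\nabla\langle\ell,y\rangle}^2=p\,r(\ell,\ell)$ there. Since $\abs y\leq\Lambda$, Lemma~\ref{lemma:killing} gives $pr\leq c(\min\tau)\id$. Taking determinants, $p^{-2}\leq c(\min\tau)^3$. This bounds both $p$ and $\min\tau$ from below. It follows that $r$ is bounded above, and then below because $\det r=p^{-5}$. Finally, Lemma~\ref{lemma:heat} gives $\int\tau^2dv\leq c\cH\leq c(\int\tau^2dv)^{1/2}$.
\end{proof}

\begin{lemma}\label{lemma:regularity}
Consider a family of smooth functions $h$ which is bounded in $C^0$, satisfies \eqref{eqn:bounds} uniformly, and has $\cM(h)$ bounded in $L^1$. Then, for all $\gamma<1$ and $2<s<3$, the functions $h$, $p$ and $q$ are bounded in $C^{2,\gamma}$, $W^{2,s}$ and $W^{1,s/2}\cap L^s$ respectively.

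If moreover $\cM(h)=a\det r+m$ on an open set, where the constants $a$ are bounded and $m$ is bounded in $C^\infty$, then $h$ is locally bounded in $C^\infty$ on that set.
\end{lemma}
\begin{proof}
The equations \eqref{eqn:system} are uniformly elliptic. The second one has right-hand side bounded in $L^2$, and $2>3/2$, so the De Giorgi-Nash theorem bounds a H\"older norm of $p$. In an affine chart, the first one is a Monge-Amp\`ere equation for a uniformly convex function. Caffarelli's estimate \cite{Caffarelli} then bounds a H\"older norm of $r$, and the Calder\'on-Zygmund estimate bounds $p$ in $W^{2,2}$.

The right-hand side of the third equation is now bounded in $L^1$. By \cite{LSW}, $q$ is bounded in $W^{1,s/2}\cap L^s$ for $s<3$. Going back, $p$ is bounded in $W^{2,s}\subset C^{2-3/s}$, and $h$ in $C^{2,\gamma}$.

Where $m$ is controlled, the third equation bounds $q$ locally in $W^{2,s/2}$. For $s$ close to $3$, this space embeds in $L^{s'}$ with $s'>3$. So $p$ is locally bounded in $W^{2,s'}$, and $q$ in $W^{2,s'/2}$, hence in a H\"older space. The Schauder estimates, applied to the three equations in turn, give the rest.
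\end{proof}

\section{Solution of the Minkowski problem}
In this section we solve $\cM(h)=m$. We call a finite positive measure $m$ on $S^3$ \emph{balanced} if
\[\int\xi\,dm=0,\qquad\kappa(m):=\min_{\abs e=1}\int\abs{\langle\xi,e\rangle}\,dm>0 .\]
We write $\abs m$ for its mass, and identify a function with its product by $d\xi$. The idea is to deform the equation through the family
\begin{equation}\label{eqn:family}
\cM(h)=6(1-t)\det r+tm,\qquad 0\leq t\leq1,
\end{equation}
whose solutions for $t=0$ can be classified. Solutions are always understood to have $r>0$ and $\tau>0$. We remove translations by requiring $h$ to be orthogonal to the linear functions.

\begin{lemma}\label{lemma:position}
Let $m$ be smooth and balanced, and let $0<t\leq1$. Then every smooth solution of \eqref{eqn:family} satisfies
\begin{equation}\label{eqn:position}
\int y\otimes\xi\,dm=\frac14\Bigl(\int h\,dm\Bigr)\id .
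\end{equation}
Moreover, it satisfies \eqref{eqn:bounds} and $\abs h\leq c$, where $c$ depends only on an upper bound for $\abs m$ and $\kappa(m)^{-1}$.
\end{lemma}
\begin{proof}
By the divergence theorem, $\int y\otimes\xi\,\det r\,d\xi=\Vol(K)\id$. Together with \eqref{eqn:moments}, this gives \eqref{eqn:position} and
\begin{equation}\label{eqn:scale}
2\cH=24(1-t)\Vol(K)+t\int h\,dm .
\end{equation}
The integrals against $m$ do not change if $K$ is translated. Let $d$ be the diameter of $K$. Comparing $K$ with a segment of length $d$ contained in it, we get
\[\tfrac12\kappa(m)\,d\leq\int h\,dm\leq\abs m\,d.\]
Evaluating \eqref{eqn:position} on $e\otimes e$ shows that the width of $K$ in any direction $e$ is at least $\int h\,dm/(4\abs m)$. So all widths are comparable to $d$, and $K$ contains a ball of radius comparable to $d$.

Since $h$ is admissible, Proposition~\ref{prop:estimate} applies after a translation and a dilation. It shows that $\cH$ is comparable to $d^{4/5}$. By \eqref{eqn:scale}, $d^{4/5}$ is comparable to $(1-t)d^4+td$. This bounds $d$ above and below, and the statement follows.
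\end{proof}

The next argument combines a maximum principle with an integral identity, in the manner of \cite{Weinberger}.

\begin{lemma}\label{lemma:ellipsoid}
If $h$ is a smooth solution of \eqref{eqn:family} with $t=0$, then $K$ is an ellipsoid.
\end{lemma}
\begin{proof}
We have $E=6$. Evaluating \eqref{eqn:E} at a minimum of $\tau$ gives $\tau\geq3$. Place the origin inside $K$, so that $\varrho=h/p$ is positive. By \eqref{eqn:laplace}, $\Delta\varrho+\tau\varrho=3$. Taking the trace in \eqref{eqn:moments}, we find
\[2\cH=6\int\varrho\,dv\leq2\int\tau\varrho\,dv=6\int dv\leq2\cH .\]
Therefore $\tau=3$, and then $S=\id$ by \eqref{eqn:E}. So $\partial K$ is a compact affine sphere, which is an ellipsoid by the theorem of Blaschke and Deicke (see \cite{LSZ}).
\end{proof}

\begin{theorem}\label{thm:minkowski}
For every balanced measure $m$, the system \eqref{eqn:system} has a weak solution such that $r>0$, $\inf\tau>0$ and
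\[h\in C^{2,\gamma},\qquad p\in W^{2,s},\qquad q\in W^{1,s/2}\cap L^s\qquad(\gamma<1,\ 2<s<3).\]
The solution is smooth outside the support of $m$, and everywhere if $m$ is smooth.
\end{theorem}
\begin{proof}
Assume first that $m$ is smooth. Let $\mathcal X$ and $\mathcal Y$ be the subspaces of $C^{6,1/2}(S^3)$ and $C^{0,1/2}(S^3)$ orthogonal to the linear functions. Let $\mathcal U\subset\mathcal X$ be the open set where $r>0$ and $\tau>0$. By \eqref{eqn:moments},
\[\Theta_{t,m}(h)=\cM(h)-6(1-t)\det r-tm\]
defines a smooth map $\mathcal U\to\mathcal Y$. The principal part of its derivative is that of $\frac15p^2\det r\,\bigl(\tr(r^{-1}D^2)\bigr)^3$, so the map is Fredholm of index zero. Its zeros are smooth by elliptic regularity. By Lemmas~\ref{lemma:position} and~\ref{lemma:regularity}, the zeros lie in a compact subset of $\mathcal U$. This subset can be chosen independent of $t\in(0,1]$, and of the measure along the segment from the constant $6$ to $m$.

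The function $h=1$ is a zero of $\Theta_{t,6}$ for all $t$. Let $v$ be a spherical harmonic of degree $l$, and set $\mu=(l-1)(l+3)$. The variation of $h=1$ in the direction $v$ gives
\[\delta\det r=-\mu v,\qquad\delta p=\tfrac\mu5v,\qquad\delta\tau=\tfrac{\mu(5-\mu)}5v,\qquad\delta E=(\mu+7)\,\delta\tau .\]
Therefore the derivative of $\Theta_{t,6}$ multiplies $v$ by
\begin{equation}\label{eqn:eigenvalue}
-\tfrac\mu5\bigl((\mu-5)(\mu+7)+30t\bigr).
\end{equation}
For $t\in(0,1]$ this vanishes only if $l=1$, so $h=1$ is a nondegenerate zero. For $t=0$ it vanishes only if $l=1$ or $l=2$.

We claim that $h=1$ is the only zero of $\Theta_{t,6}$ when $t>0$ is small. For a trace-free symmetric matrix $B$, integration by parts gives
\[\int\langle B\xi,y\rangle\,d\xi=5\int h\,\langle B\xi,\xi\rangle\,d\xi.\]
So, by \eqref{eqn:position}, a zero has no component of degree two. Take zeros $h_k$ with $t_k\to0$. By compactness and Lemma~\ref{lemma:ellipsoid}, a subsequence converges to the support function of a centred ellipsoid, again with no component of degree two. This ellipsoid is a ball: the integral of $\bigl(\sum a_i^2\xi_i^2\bigr)^{1/2}(\xi_i^2-\xi_j^2)$ has the sign of $a_i^2-a_j^2$, as one sees by exchanging $\xi_i$ and $\xi_j$. The equation forces its radius to be one.

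Now restrict $\Theta_{t,6}$ to functions with no components of degree one or two, and project the image onto the same kind of functions. By \eqref{eqn:eigenvalue}, the resulting map has invertible derivative at $t=0$, $h=1$. The implicit function theorem gives $h_k=1$ for large $k$ in the subsequence, which proves the claim.

Fix a small $t_0>0$ and join $(t_0,6)$ to $(1,m)$ by a segment. We obtain a smooth homotopy of Fredholm maps of index zero, with compact zero set. At one end there is exactly one zero, and it is nondegenerate. By the invariance of the degree modulo two \cite{Smale}, $\Theta_{1,m}$ has a zero.

For general $m$, let $m_k$ be its convolution with the round heat kernel at time $1/k$. These measures are smooth and balanced, with $\abs{m_k}=\abs m$ and $\kappa(m_k)\to\kappa(m)$. They converge to $m$ weakly, and to zero smoothly outside the support of $m$. Lemmas~\ref{lemma:position} and~\ref{lemma:regularity} apply uniformly to the corresponding solutions. Along a subsequence, $h_k$ converges in $C^{2,\gamma}$, and $q_k$ converges weakly in $W^{1,s/2}$ and strongly in $L^s$. By the second equation in \eqref{eqn:system}, $p_k$ then converges strongly in $W^{2,s}$. Hence we can pass to the limit in \eqref{eqn:system}.
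\end{proof}

\section{Extension across the singular orbits}
In this section we apply Theorem~\ref{thm:minkowski} to a sum of point masses, and show that the resulting $\G$-structure closes up smoothly.

Let $u_1,\dots,u_N\in\Z^4$ be distinct primitive vectors which span $\R^4$ and add up to zero. The points $\xi_\alpha=u_\alpha/\abs{u_\alpha}$ are distinct, and the measure
\[m=20\pi\sum_\alpha\abs{u_\alpha}\,\delta_{\xi_\alpha}\]
is balanced. Let $h$ be a solution given by Theorem~\ref{thm:minkowski}.

Fix one weight $u=u_\alpha$. Choose oriented coordinates $X$ centred at $\xi_\alpha$ in which $g(0)$ is Euclidean, and let $\rho=\abs X$. We write $f=O_-(\rho^b)$ if $\partial^kf=O(\rho^{b-k-\epsilon})$ for all $k\geq0$ and all $\epsilon>0$. Set $a=\abs u\,p(0)$, so that $u=a\,x(0)$.

\begin{lemma}\label{lemma:asymptotics}
Near $\xi_\alpha$ we have
\[r=r(0)+O_-(\rho),\qquad p=p(0)+O_-(\rho),\qquad\tau=\frac{5a}\rho+O_-(1).\]
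\end{lemma}
\begin{proof}
Let $h_2$ be the Taylor polynomial of $h$ of degree two. For small $\epsilon$ and $\lambda$, consider the functions
\[h_\lambda=\lambda^{\epsilon-3}(h-h_2)(\lambda X),\quad p_\lambda=\lambda^{\epsilon-1}\bigl(p(\lambda X)-p(0)\bigr),\quad q_\lambda=\lambda^{1+\epsilon}q(\lambda X)\]
on the annulus $\frac12<\abs X<4$. Take $\gamma=1-\epsilon$ and $s=3/(1+\epsilon)$ in Theorem~\ref{thm:minkowski}. Then these functions are bounded in $C^{2,\gamma}$, $W^{2,s}$ and $L^s$, uniformly in $\lambda$.

They satisfy the rescaled form of \eqref{eqn:system} with $m=0$. In the first equation we subtract the value at the origin and divide by $\lambda^{1-\epsilon}$; this gives a uniformly elliptic equation for $h_\lambda$, with right-hand side controlled by $p_\lambda$. The second equation keeps its form. In the third, the term quadratic in $\partial^2p_\lambda$ acquires the factor $\lambda^{1-\epsilon}\leq1$. The iteration at the end of the proof of Lemma~\ref{lemma:regularity} therefore bounds all derivatives on $1\leq\abs X\leq2$, uniformly in $\lambda$. This proves the first two formulae, and also $q=O_-(\rho^{-1})$.

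Now freeze the coefficients in the third equation of \eqref{eqn:system}. We have $(U-U(0))Dq=O_-(\rho^{-1})$ and $\cof r_p=O_-(\rho^{-2})$. Since $g^{-1}dv=p^2U\,d\xi$, the Euclidean Laplacian of $q$ satisfies
\[-\Delta_0q=20\pi\abs u\,p(0)^2\,\delta_0+O_-(\rho^{-2})\]
in the sense of distributions. The Newtonian potential of the last term is $O_-(1)$. Thus $q=5\abs u\,p(0)^2/\rho+O_-(1)$.
\end{proof}

It follows that $g$, $x$ and $y_i$ differ from their values at the origin by $O_-(\rho)$, whilst $n$ and $x_i$ are $O_-(1)$ and $S=O_-(\rho^{-1})$. Here the frame is obtained from the coordinates by orthonormalization. By \eqref{eqn:F},
\begin{equation}\label{eqn:monopole}
F=u\,{*_0}\,d\Bigl(\frac1{2\rho}\Bigr)+O_-(\rho^{-1}).
\end{equation}
On the complement of the points $\xi_\alpha$, the form $F$ is closed by Lemma~\ref{lemma:F}, and its periods are $-2\pi u_\alpha\in2\pi\Z^4$. So it is the curvature of a connection $\theta$ on a principal $T$-bundle $M^\circ$. By Proposition~\ref{prop:ansatz}, $M^\circ$ carries a nearly parallel structure $\varphi$.

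\begin{proposition}\label{prop:extension}
The manifold $M^\circ$ can be compactified to a smooth nearly parallel $\G$-manifold $M$ with an action of $T$, by adding one orbit over each $\xi_\alpha$. The weight of this orbit is $u_\alpha$.
\end{proposition}
\begin{proof}
Since $u$ is primitive, $T=S^1\times T^3$, where $u$ generates the first factor. Let $\R^4\setminus\{0\}\to\R^3\setminus\{0\}$ be the Hopf fibration, with $\rho=R^2/2$ for $R$ the radius in $\R^4$. Let $\vartheta$ be its standard connection, with $d\vartheta=*_0d(1/2\rho)$. The flat metric of $\R^4$ is then $2\rho\,\vartheta^2+dX^2/2\rho$, and the forms
\[\sigma^i=\vartheta\wedge dX^i-\frac1{2\rho}\,{*_0}dX^i\]
are the constant forms of a hyperk\"ahler triple \cite{GH}.

The error term in \eqref{eqn:monopole} is closed. Integrating it along rays from the origin gives a primitive of size $O_-(1)$. A punctured ball is simply connected, so a connection over it is determined up to isomorphism by its curvature. We can thus identify $M^\circ$ near $\xi_\alpha$ with an open set in $(\R^4\setminus\{0\})\times T^3$, in such a way that
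\[\theta=u\,\vartheta+b_i\,dt^i+O_-(1)\,dX .\]
Here the $t^i$ are linear coordinates on $T^3$, chosen so that the corresponding basis $b_i$ of its Lie algebra satisfies $\langle y_i(0),b_j\rangle=\delta_{ij}$. We define $M$ by adding $\{0\}\times T^3$ for each $\alpha$.

Consider the coframe $\rho^{1/2}\vartheta$, $\rho^{-1/2}dX^i$, $dt^i$. Its Cartesian components are smooth on $\R^4\setminus\{0\}$ and homogeneous of degree zero. We have $\theta^0=\langle n,\theta\rangle$ and $\theta^i=\langle y_i,\theta\rangle$, where $\langle n,u\rangle=a+O_-(\rho)$ and $\langle y_i,u\rangle=O_-(\rho)$. Therefore the forms
\[\rho^{1/2}(\theta^0-a\vartheta),\qquad\theta^i-dt^i,\qquad\rho^{-1/2}(\omega^i-dX^i)\]
have components $O_-(\rho^{1/2})$ in this coframe. Also, $\rho\tau=5a+O_-(\rho)$. By \eqref{eqn:phi}, $\varphi$ differs from the constant $\G$-structure
\[dt^{123}+\frac a4\,dt^i\wedge\sigma^i\]
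by a form which is $O(R^{1-\epsilon})$, with Cartesian derivatives $O(R^{-\epsilon})$. So $\varphi$ extends to a $\G$-structure on $M$ of class $W^{1,s}$ for every finite $s$.

Its metric $g_M$ is Einstein outside a submanifold of codimension four. We pass to harmonic coordinates, which are of class $W^{2,s}$ (see \cite{DK} and \cite[Chapter~3]{Taylor}). Away from that submanifold, the Einstein equation reads
\[\partial_i\bigl(g_M^{ij}\,\partial_j g_M\bigr)=Q(g_M,\partial g_M)-12g_M,\]
with $Q$ quadratic in $\partial g_M$. It holds weakly everywhere, because the gradients of the cutoff functions around a submanifold of codimension four tend to zero in $L^2$. Since $s$ is arbitrarily large, elliptic regularity shows that $g_M$ is smooth in the harmonic atlas. The Killing equation expresses $\nabla\varphi$ as a constant multiple of $*\varphi$, so $\varphi$ is smooth as well. The torus acts by isometries, hence smoothly. The multi-moment map is $x$, and $u=a\,x(0)$ with $a>0$, so the weight is $u$.
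\end{proof}

Combining Propositions~\ref{prop:necessary} and~\ref{prop:extension}, we obtain the main theorem.

\begin{theorem}\label{thm:main}
Let $u_1,\dots,u_N$ be primitive vectors in $\Z^4$. The following are equivalent:
\begin{itemize}
\item there is a compact connected nearly parallel $\G$-manifold with an effective action of $T^4$ by automorphisms, whose weights are $u_1,\dots,u_N$;
\item the vectors are distinct, span $\R^4$, and satisfy $u_1+\dots+u_N=0$.
\end{itemize}
The manifold is simply connected if and only if the weights generate $\Z^4$.
\end{theorem}

\begin{corollary}\label{cor:topology}
Every manifold $M$ as in Theorem~\ref{thm:main} is proper, and
\[b_2(M)=N-5,\qquad b_3(M)=3N-10.\]
Simply connected examples exist for every $b_2\geq0$. For every $b_2\geq1$ there are infinitely many non-isomorphic ones.
\end{corollary}
\begin{proof}
To prove properness, we may pass to the universal cover. By \cite{Bar}, the cone has holonomy $\Spin(7)$, $\SU(4)$, $\mathrm{Sp}(2)$ or $\{1\}$. The torus acts on its parallel spinors and fixes one of them. The cone is not flat, because the automorphism group would be $\Spin(7)$, which has rank three.

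In the two intermediate cases, note that a parallel homogeneous form on a cone is exact, so it vanishes on the orbits of any torus that preserves it. For $\SU(4)$, the space of parallel spinors is a plane, on which $T$ must act trivially. The generic orbit is then Lagrangian and annihilates the holomorphic volume form, which is impossible. For $\mathrm{Sp}(2)$, the space has dimension three, so a three-torus acts trivially on it. Its orbits are isotropic for all three K\"ahler forms, so they have dimension at most two, a contradiction.

The free part $M^\circ$ is a $T$-bundle over $S^3$ minus $N$ points. The second homology of the base is generated by small spheres $s_\alpha$, with the single relation $\sum s_\alpha=0$. In the homology spectral sequence, the differential sends $s_\alpha\otimes w$ to $\pm u_\alpha\wedge w$ for $w\in\Lambda^k\Q^4$, and is onto $\Lambda^{k+1}\Q^4$. Thus
\[b_2(M^\circ)=(N-1)-4,\qquad b_3(M^\circ)=4(N-1)-6.\]
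Adding the singular orbits does not change $H_2$. In $H_3$ it kills the classes $s_\alpha\otimes u_\alpha$ of the normal spheres. These $N$ classes are independent: a relation with coefficients $c_\alpha$ would make $c_\alpha u_\alpha$ independent of $\alpha$, hence zero. This gives the Betti numbers.

Finally, let $e_1,\dots,e_4$ be the standard basis and $k\geq1$. For $N$ odd, take the $e_i$ and $-\sum e_i$. For $N$ even, take the $e_i$, $(k,1,0,0)$ and $(-k-1,-2,-1,-1)$. Complete the list with pairs $\pm(k+j,0,1,0)$, $j=1,2,\dots$, until it has $N$ elements. If $N\geq6$, the largest determinant of four weights tends to infinity with $k$. The torus $T$ is maximal in the automorphism group, and maximal tori are conjugate. So this determinant is an invariant of the $\G$-structure.
\end{proof}

\begin{example}
The least possible number of weights is five. In the simply connected case, any four of them form a basis of $\Z^4$, so up to $\mathrm{GL}(4,\Z)$ they are
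\[e_1,\quad e_2,\quad e_3,\quad e_4,\quad -e_1-e_2-e_3-e_4 .\]
The differentials in the spectral sequence above are then onto over $\Z$, and $H_2(M;\Z)=0$. We obtain a $2$-connected Einstein seven-manifold with a Killing spinor and $b_3=5$. A compact Sasakian seven-manifold has even $b_3$ (see \cite{BG}). Hence this manifold carries no Sasakian structure, and in particular its metric cannot be obtained by squashing a $3$-Sasakian one.
\end{example}

\end{document}
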